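# The centre of parabolic category $\mathcal O$ in all types

Claude

*Autonomous unpublished manuscript*

**Abstract.** Brundan and Stroppel proved that the centre of a regular block of parabolic category $\mathcal O$ for $\mathfrak{gl}_n$ is the cohomology ring of a Springer fibre. We determine the centre, as a graded ring, for every semisimple Lie algebra, every parabolic subalgebra and every central character. The dimension of the centre of a block always equals the number of its simple modules. For regular integral blocks we construct a homomorphism from the cohomology of the Springer fibre to the centre and decide exactly when it is an isomorphism.

## 1. Results

Let $\mathfrak g$ be a complex semisimple Lie algebra with Cartan subalgebra $\mathfrak h$ and Weyl group $(W,S)$. For $I\subseteq S$ let $W_I$ be the parabolic subgroup, $w_I$ its longest element and $\mathfrak p_I$ the parabolic subalgebra. Put $w_0=w_S$.

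Let $\mathcal O_J$ be an integral block of $\mathcal O$ whose dominant weight has dot-stabiliser $W_J$. Let $\mathcal O^I_J$ be its subcategory of locally $\mathfrak p_I$-finite modules, and write $\mathcal O^I=\mathcal O^I_\emptyset$. The centre $Z(\mathcal O^I_J)$ carries the Koszul grading [BGS]. **We halve all degrees**, so that $Z_i$ is to be compared with $H^{2i}$.

### Previously known results

* For $I=\emptyset$, in all types, the centre is the cohomology of a partial flag variety (Soergel [So1]).
* In type $A$, $Z(\mathcal O^I)$ is the cohomology of a Springer fibre (Brundan [B1, B2], Stroppel [St]). Shuffling functors make it the $W$-module $\operatorname{Ind}_{W_I}^W\mathbb C$ [St].
* In type $A$, $\dim Z(\mathcal O^I_J)$ is the number of simple modules [B1], and $Z(\mathcal O^I_J)$ is the cohomology of a Spaltenstein variety (Brundan–Ostrik [BO]).
* Ehrig and Stroppel [ES] treated the regular block in type $D_n$ with Levi subalgebra of type $A_{n-1}$.

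To my knowledge, not even the dimension of the centre was known in general. The type $A$ proofs depend on the surjectivity of $Z(U\mathfrak g)\to Z(\mathcal O^I)$, which fails in other types.

### New results

Let $R=S(\mathfrak h)=\mathbb C[\mathfrak h^*]$, with $\mathfrak h$ in degree $1$. Fix any $u\in\mathfrak h^*$ with stabiliser $W_I$ and put
$$X=Wu,\qquad Y=\operatorname{Fun}(X,\mathbb C),\qquad \Omega=\sum_{s\text{ a reflection}}s\in\mathbb CW .$$
Let $\omega_0$ be the **least eigenvalue** of $\Omega$ on $Y$, and let $\Gamma\subseteq Y$ be its eigenspace. Let $e\in\mathbb CW$ be the central idempotent projecting onto the representations on which $\Omega\le\omega_0$. Filter $Y$ by
$$G_i=R_{\le i}\cdot\Gamma .$$

Let $X_J$ be the set of free $W_J$-orbits in $X$. Its cardinality is the number of simple objects of $\mathcal O^I_J$. Let $Y_J\subseteq Y$ be the space of $W_J$-anti-invariant functions. Point stabilisers in $W_J$ are generated by reflections, so $Y_J$ is a free $\operatorname{Fun}(X_J)$-module of rank one. Define
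$$F_i=\{z\in \operatorname{Fun}(X_J): z\,(G_k\cap Y_J)\subseteq G_{k+i}\text{ for all }k\}.$$
For $J=\emptyset$ this is simply $F_i=\{z\in Y: z\Gamma\subseteq R_{\le i}\Gamma\}$. Finally put $a=\mathbf a(w_0w_I)$, where $\mathbf a$ is Lusztig's function.

**Theorem A.**

1. For all $\mathfrak g,I,J$ there is an isomorphism of graded algebras
$$Z(\mathcal O^I_J)\cong\operatorname{gr}_F\operatorname{Fun}(X_J).$$
2. For every block of every parabolic category $\mathcal O$, integral or not, the dimension of the centre equals the number of simple modules.
3. The action of shuffling functors on $Z(\mathcal O^I)$ factors through $W$, and $Z(\mathcal O^I)\cong\operatorname{Ind}_{W_I}^W\mathbb C$.
4. Define virtual representations of $W$ by $h_n=0$ for $n<0$, $h_0=[\Gamma]$, and
$$h_n=(1-e)\sum_{i\ge1}(-1)^{i-1}[\Lambda^i\mathfrak h]\otimes h_{n-i}\qquad(n>0).$$
Then $[Z_i(\mathcal O^I)]=h_{a-i}$. Moreover, $\dim Z_i(\mathcal O^I_J)$ is the multiplicity of the sign character of $W_J$ in $h_{a-\ell(w_J)-i}$.

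Now let $\mathfrak g'$ be any semisimple Lie algebra with Weyl group $(W,S)$, for example $\mathfrak g$ or its Langlands dual. Let $\nu$ be a regular nilpotent element in its Levi subalgebra of type $I$, and let $\mathcal B_\nu$ be the Springer fibre.

**Theorem B.** There is a $W$-equivariant homomorphism of graded $R$-algebras $\Phi:H^{2*}(\mathcal B_\nu)\to Z(\mathcal O^I)$. The following are equivalent:

1. $\Phi$ is an isomorphism.
2. The two sides are isomorphic as graded vector spaces.
3. $\dim\mathcal B_\nu=a$, and the number of irreducible components of $\mathcal B_\nu$ equals the number of indecomposable projective-injective modules in $\mathcal O^I$.

Condition 3 holds in type $A$, so we recover the main theorem of [St]. It can fail even in simply laced type (§7).

**Method.** The centre is dual to the trace of the category of projective-injective modules. In §5 we show that this trace is a quotient of a universal $R\rtimes W$-module $K$. In §§3–4 we compute $K$ by a positivity argument with Dunkl operators. A deformation then gives the opposite inequality and the ring structure. The use of deformations follows [So1, St], and the use of functions on an orbit follows Garsia–Procesi [GP].

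## 2. Preliminaries

Put $\mathcal A=R\rtimes W$ and $R^J=R^{W_J}$. Let $W^I$ be the set of shortest representatives of $W/W_I$, with longest element $w^I=w_0w_I$.

The *trace* of a linear category is $\operatorname{Tr}\mathcal C=\bigoplus_C\operatorname{End}(C)/\langle fg-gf\rangle$. For an algebra, $\operatorname{Tr}E=E/[E,E]$. The trace is Morita invariant.

We use the following known results.

**(K1) Soergel bimodules** [So2, EL]. Let $\mathcal S$ be the rigid monoidal category of Soergel bimodules over $R$, with morphisms of all degrees. We write tensor products by juxtaposition. The indecomposables are the $B_w$, $w\in W$. The algebra $\operatorname{End}(\bigoplus B_w)$ is non-negatively graded, and its degree zero part is spanned by the identities of the $B_w$.

Put $b_w=[1_{B_w}]$. There is an isomorphism of graded algebras $\operatorname{Tr}\mathcal S\cong\mathcal A$, which we normalise by $b_s=1-s$. The $b_w$ form the signed Kazhdan–Lusztig basis of $\mathbb CW$. In particular $b_w\in\pm w+\sum_{v<w}\mathbb Cv$.

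**(K2) Cells** [L1, Chs. 4–5; L2; GI, §2]. Write $v\preceq w$ if $B_w$ is a summand of some $DB_vD'$ with $D,D'\in\mathcal S$, and $v\preceq_Lw$ if one can take $D'=R$.

If $v\preceq w$, then $\mathbf a(v)\le\mathbf a(w)$, with equality only when $v\sim w$. Multiplication by $w_0$ reverses $\preceq$. If $v\preceq_Lw$ and $v\sim w$, then $v\sim_Lw$.

An irreducible representation $\chi$ belonging to the two-sided cell of $w$ has $a$-invariant $\mathbf a(w)$ and does not occur in $R_i$ for $i<\mathbf a(w)$. On it, $\Omega$ acts by
$$\omega(w)=\mathbf a(w_0w)-\mathbf a(w).$$

**(K3) Soergel's functor** [So1, So2]. For $B\in\mathcal S$ put $\bar B=B\otimes_R\mathbb C$. Then $\operatorname{Hom}(B,B')\otimes_R\mathbb C=\operatorname{Hom}_R(\bar B,\bar B')$. The category of projectives in $\mathcal O_J$ is equivalent to the category of summands of the $\bar B$, viewed as $R^J$-modules. Translation onto and out of the wall correspond to restriction and induction. For $J=\emptyset$, $\bar B_w$ corresponds to $P(w^{-1}\cdot0)$.

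**(K4) Projective-injective modules.** The indecomposable projective-injectives in $\mathcal O^I$ are indexed by the left cell $\mathcal L$ of $w^I$ [Ir]. Let $Q\in\mathcal O^I_J$ be a projective-injective module having all indecomposable ones as summands. Then $Z(\mathcal O^I_J)=Z(\operatorname{End}Q)$, by the double centraliser property [MS]. The algebra $\operatorname{End}Q$ is symmetric [MS, HL], with a homogeneous symmetrising form supported in degree $a-\ell(w_J)$. The degree comes from the graded lengths computed in [CM]. The category $\mathcal O^I$ is indecomposable.

**(K5) Flatness** [LW]. Let $\mathcal K\subset\mathcal S$ be the left tensor ideal of sums of shifts of the $B_w$ with $w\notin W^I$. In the quotient $\mathcal S/\mathcal K$, the morphism spaces are free of finite rank over $\mathbb C[(\mathfrak h^*)^{W_I}]$, acting from the right.

Let $\mathcal I\subset\mathcal S$ consist of sums of shifts of the $B_w$ with $\omega(w)\le\omega_0$. By (K2) it is a two-sided tensor ideal.

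**Lemma 2.1.**

(a) The $b_w$ with $B_w\in\mathcal I$ span $e\,\mathbb CW$.

(b) For $w\in W^I$ we have $B_w\in\mathcal I$ if and only if $w\in\mathcal L$. The module $\Gamma$ is the cell module of $\mathcal L$.

(c) Let $N\ne0$ be a finite-dimensional $\mathcal A$-module on which $R^W$ acts by evaluation at $u$. Then $\dim N\ge|X|$ and $eN\neq0$. In particular, $Y$ is a simple $\mathcal A$-module.

*Proof.* (a) The semisimple operator $\Omega$ is triangular in the basis $b_w$ with respect to $\preceq$. Its diagonal entries $\omega(w)$ decrease along $\preceq$.

(b) We have $Y\cong\mathbb CW/\sum_{s\in I}\mathbb CWb_s$, with basis $\{b_w:w\in W^I\}$. Each $w\in W^I$ lies below $w^I$ in the left weak order, so $w\preceq_Lw^I$. By (K2), $\omega(w)\ge\omega(w^I)$, with equality exactly when $w\in\mathcal L$. Thus $\omega_0=\omega(w^I)$, and (b) follows.

(c) We have $N=\operatorname{Ind}_{W_I}^WN_u$, where $N_u\neq0$ is the generalised $u$-eigenspace of $R$. This gives the inequality.

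Since $w^I$ is minimal in its coset, the component of $b_{w^I}$ in $\mathbb C[w^IW_I]$ is $\pm w^I$. Hence $b_{w^I}$ is injective on $N_u$. As $b_{w^I}\in e\,\mathbb CW$, we get $eN\ne0$. ∎

## 3. A vanishing theorem

Call a graded $\mathcal A$-module $H$ *admissible* if it is generated by $H_0$, $H_0\cong\Gamma$, and $eH_{>0}=0$.

**Theorem 3.1.** There is an admissible module $K$ with $(1-e)\operatorname{Tor}^R_i(K,\mathbb C)=0$ for all $i$. Every admissible module is a quotient of $K$.

Kato [Ka] proved statements of this kind geometrically, for orders coming from Springer correspondences. We need the order given by $\Omega$. The proof combines the homotopy formula of Dunkl–de Jeu–Opdam [DJO] with an inductive version of Bochner's method.

*Proof.* **Step 1: Dunkl operators.** Let $y_1,\dots,y_r$ be a real orthonormal basis of $\mathfrak h$, with dual basis $x_1,\dots,x_r$. For each reflection $s$ choose a real root $\alpha_s=\sum_i\alpha_{s,i}x_i$, scaled to have squared length $2$. On $\Delta=\mathbb C[x]\otimes\Gamma^*$ let $W$ act diagonally, and put
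$$y_i(f\otimes v)=-\sum_s\alpha_{s,i}\frac{f-sf}{\alpha_s}\otimes sv .$$

This is a standard module for the rational Cherednik algebra at $t=0$ [EG]. In particular the $y_i$ commute, so $\Delta$ is an $\mathcal A$-module. It carries the usual contravariant Hermitian form $\langle\ ,\ \rangle$. This form is $W$-invariant, positive definite on $\Delta_0$, makes distinct degrees orthogonal, and makes $x_i$ adjoint to $y_i$. It may be degenerate or indefinite.

Write $L=\Omega-\omega_0$, acting on any $W$-module. The definition of $y_i$ gives
$$\sum_ix_iy_i=L,\qquad[y_i,x_j]=-\sum_s\alpha_{s,i}\alpha_{s,j}\,s .$$

Let $\Lambda=\Lambda(\mathfrak h^*)$, with its standard inner product. Let $\xi_i=x_i\wedge-$, with adjoint $\iota_i$. On $\Delta\otimes\Lambda$ put
$$d=\sum_i y_i\otimes\xi_i,\qquad\partial=\sum_i x_i\otimes\iota_i .$$
These operators are $W$-equivariant and mutually adjoint, and $d^2=0$. A reflection $s$ acts on $\Lambda$ by $1-\sum_{i,j}\alpha_{s,i}\alpha_{s,j}\xi_i\iota_j$. Therefore
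$$d\partial+\partial d=\sum_ix_iy_i\otimes1+\sum_{i,j}[y_i,x_j]\otimes\xi_i\iota_j=L, \tag{1}$$
where $L$ now refers to the diagonal action on $\Delta\otimes\Lambda$.

**Step 2: a submodule.** Let $\Delta_n^+$ be the sum of the eigenspaces of $L$ in $\Delta_n$ with positive eigenvalue. Put $U_n=0$ for $n<0$, $U_0=\Delta_0$, and
$$U_n=\{v\in\Delta_n^+: y_iv\in U_{n-1}\text{ for all }i\}\qquad(n>0).$$
Then $U=\bigoplus U_n$ is an $\mathcal A$-submodule. For $n\geq0$ and $\lambda\in\mathbb R$, let $C^p_{n,\lambda}$ be the $\lambda$-eigenspace of $L$ on $U_{n-p}\otimes\Lambda^p$. These spaces form a complex under $d$.

If $v\in U_n$ with $n>0$ and $dv=0$, then $Lv=0$ by (1), so $v=0$. If $\lambda>0$ and $w\in C^1_{n,\lambda}$ is a cocycle, then $w=d(\partial w/\lambda)$ by (1), and $\partial w/\lambda\in U_n$ by the definition of $U_n$. Thus
$$H^0(C_{n,\lambda})=0\ \ (n>0),\qquad H^1(C_{n,\lambda})=0\ \ (\lambda>0).\tag{2}$$

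**Step 3: positivity.** We prove the following by induction on $n$.

> $(P_n)$ The form is positive definite on $U_n$. If $\pi:\Delta_n\to U_n$ is the resulting orthogonal projection, then $\langle v,v\rangle\le|\pi v|^2$ for all $v\in\sum_ix_iU_{n-1}$.

This is clear for $n\le0$. Let $n>0$ and assume $(P_m)$ for all $m<n$.

If $0\ne v\in C^0_{n,\lambda}$, then $\lambda>0$, and $\lambda\langle v,v\rangle=|dv|^2>0$ by (1) and (2). Distinct eigenspaces of $L$ are orthogonal, so the form is positive definite on $U_n$.

Hence $C=C_{n,\lambda}$ is a complex of finite-dimensional Hilbert spaces, in which $d$ has adjoint $\delta=\pi\partial$. Put $\Box=d\delta+\delta d$. For $w\in C^p$, (1) gives
$$\langle\Box w,w\rangle-\lambda|w|^2=|\pi\partial w|^2-\langle\partial w,\partial w\rangle.\tag{3}$$
For $p=0$ the right side is zero. For $p\ge2$ it is non-negative: apply $(P_{n-p+1})$ to the components of $\partial w$ in an orthonormal basis of $\Lambda^{p-1}$. So $\Box\ge\lambda$ on $C^p$ for all $p\neq1$.

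The same holds on $C^1$. This is trivial if $\lambda\le0$. If $\lambda>0$, then $C^1=dC^0\oplus\delta C^2$ by (2). Since $\Box$ commutes with $d$ and $\delta$, each of its eigenvalues on $C^1$ also occurs on $C^0$ or $C^2$.

Now (3) with $p=1$ gives $\langle\partial w,\partial w\rangle\le|\pi\partial w|^2$ for $w\in C^1_{n,\lambda}$. Summing over the orthogonal eigenspaces proves $(P_n)$.

We have also shown that $\Box\ge\lambda$ on the whole complex. Hence $C_{n,\lambda}$ is exact whenever $\lambda>0$.

**Step 4: conclusion.** Let $K$ be the graded dual of $U$, with $y_i$ acting by transposition. Its Koszul complex is dual to $(U\otimes\Lambda,d)$, so Step 3 gives $(1-e)\operatorname{Tor}^R_i(K,\mathbb C)=0$. By (2), $K$ is generated by $K_0=\Gamma$. By construction, $eK_{>0}=0$.

The vanishing for $i=1$ says that the kernel of $R\otimes\Gamma\to K$ is generated by elements of $e(R\otimes\Gamma)_{>0}$. These map to zero in every admissible module. ∎

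## 4. Identification of $K$

**Proposition 4.1.** $K\cong\operatorname{gr}_GY$, and $[K_n]=h_n$.

*Proof.* Since $Y$ is simple, the filtration $G$ is exhaustive. Since $eY=\Gamma$, the module $\operatorname{gr}_GY$ is admissible, hence a quotient of $K$. So for the first claim it suffices to show $\dim K=|X|$.

The minimal graded projective resolution $P_\bullet\to K$ over $\mathcal A$ has terms $R\otimes\operatorname{Tor}_i^R(K,\mathbb C)$. By Theorem 3.1 these are summands of sums of copies of $\mathcal Ae$. Thus $eP_\bullet$ is a projective resolution of $eK$ over $e\mathcal Ae$, and $\mathcal Ae\otimes_{e\mathcal Ae}eP_\bullet=P_\bullet$. Consequently
$$\mathcal Ae\otimes_{e\mathcal Ae}eK=K,\qquad\operatorname{Tor}_1^{e\mathcal Ae}(\mathcal Ae,eK)=0.\tag4$$

Make $Y[t]$ a graded $\mathcal A$-module by letting $f\in R_n$ act as $t^nf|_X$. There is an exact sequence of $e\mathcal Ae$-modules
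$$0\to eY[t]\xrightarrow{\ t\ }eY[t]\to eK\to0 .$$
Put $\tilde K=\mathcal Ae\otimes_{e\mathcal Ae}eY[t]$. By (4), $t$ is injective on $\tilde K$ and $\tilde K/t=K$. Being non-negatively graded, $\tilde K$ is free over $\mathbb C[t]$. Setting $t=1$ gives
$$\dim K=\dim(\mathcal Ae\otimes_{e\mathcal Ae}eY).$$

The module on the right is finitely generated, and $R^W$ acts on it by evaluation at $u$. So it is finite-dimensional. It surjects onto $Y$, with kernel killed by $e$. By Lemma 2.1(c) the kernel is zero. Hence $\dim K=|X|$.

Finally, the Koszul complex and Theorem 3.1 give $(1-e)\sum_{i\geq0}(-1)^i[\Lambda^i\mathfrak h\otimes K_{n-i}]=0$. For $n>0$ we have $(1-e)K_n=K_n$, so this is the recursion defining $h_n$. ∎

## 5. The trace of the projective-injective modules

### 5.1. The deformed categories

Consider the graded homomorphism $R\to\mathbb C[t]$, $f\mapsto f(tu)$. Let $\mathcal N_J$ be the category with the same objects as $\mathcal S$ and with morphism spaces
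$$\Big(\operatorname{Hom}_{R^J\otimes R}(B,B')\big/\text{maps factoring through an object of }\mathcal K\Big)\otimes_R\mathbb C[t],$$
where the tensor product uses the right action. Write $\mathcal N=\mathcal N_\emptyset$. The category $\mathcal S$ acts on $\mathcal N$ from the left.

Restriction and induction $R\otimes_{R^J}-$ preserve both $\mathcal K$ and $\mathcal I$. They give functors $\operatorname{res}:\mathcal N\to\mathcal N_J$ and $\operatorname{ind}:\mathcal N_J\to\mathcal N$ with
$$\operatorname{res}\circ\operatorname{ind}\cong\operatorname{id}^{\oplus|W_J|},\qquad\operatorname{ind}\circ\operatorname{res}\cong B_{w_J}\otimes-\tag5$$
up to grading shifts. By adjunction, $\mathcal N_J(B,B')\cong\mathcal N(\operatorname{ind}B,B')$. So by (K5) all these morphism spaces are free of finite rank over $\mathbb C[t]$.

The idempotent completion of $\mathcal N_J/t$ is the category of projectives of $\mathcal O^I_J$. Indeed, that category is obtained from the projectives of $\mathcal O_J$ by factoring out those whose maximal locally $\mathfrak p_I$-finite quotient is zero. For $J=\emptyset$ these correspond to $\mathcal K$ under (K3). Taking this quotient commutes with translation. So for general $J$ they are, by (5), the summands of restrictions of objects of $\mathcal K$.

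Put
$$E_J=\operatorname{End}_{\mathcal N_J}\Big(\bigoplus_{w\in\mathcal L}B_w\Big),\qquad\tilde H_J=\operatorname{Tr}E_J,\qquad\tilde H=\tilde H_\emptyset,\qquad H=\tilde H/t .$$
Translation preserves projective-injectives. So by (5), $E_J/t=\operatorname{End}Q$ for a module $Q$ as in (K4).

By Lemma 2.1(b), $\tilde H_J$ is the trace of the full subcategory of $\mathcal N_J$ on the objects of $\mathcal I$. In particular $\tilde H$ is a graded $\mathcal A[t]$-module. By (5), induction gives an isomorphism of graded $R^J[t]$-modules
$$\tilde H_J\cong b_{w_J}\tilde H,\qquad\text{where } b_{w_J}=\sum_{w\in W_J}\operatorname{sgn}(w)\,w.\tag6$$

### 5.2. A Lefschetz lemma

For a linear endofunctor $\mathsf F$ of a linear category $\mathcal P$, put
$$\operatorname{Tr}(\mathcal P,\mathsf F)=\bigoplus_Q\operatorname{Hom}(\mathsf FQ,Q)\Big/\big\langle hf-f\,\mathsf F(h)\ \big|\ f:\mathsf FQ\to Q',\ h:Q'\to Q\big\rangle .$$
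Suppose the morphism spaces are finite-dimensional. For $f:\mathsf FQ\to Q$ and $g:P\to\mathsf FP$, let $(f,g)$ be the trace of the operator $h\mapsto f\,\mathsf F(h)\,g$ on $\operatorname{Hom}(P,Q)$. For fixed $g$ this defines a functional on $\operatorname{Tr}(\mathcal P,\mathsf F)$.

The next lemma is a form of the non-degeneracy of the Mukai pairing (compare [Po]).

**Lemma 5.1.** Let $\mathcal P$ be the category of finitely generated projective modules over a finite-dimensional $\mathbb C$-algebra $A$ of finite global dimension. If $m\in\operatorname{Tr}(\mathcal P,\mathsf F)$ satisfies $(m,g)=0$ for all $g$, then $m=0$.

*Proof.* Identify bimodules with right exact functors. Choose a finite projective bimodule resolution $C_\bullet\to A$. Its terms are finite sums of functors $P\otimes\operatorname{Hom}(P',-)$ with $P,P'\in\mathcal P$. The complex $\mathsf FC_\bullet$ consists of projective bimodules, and $C_\bullet\mathsf F\to\mathsf F$ is a resolution. So there is a chain map $\kappa:\mathsf FC_\bullet\to C_\bullet\mathsf F$ over the identity of $\mathsf F$.

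For a bounded complex $D$ in $\mathcal P$ and a chain map $\phi:\mathsf FD\to D$, put $[\phi]=\sum(-1)^i[\phi_i]$. By the defining relations, this class depends only on the homotopy class of $\phi$.

Given $f:\mathsf FQ\to Q$, take $\phi=C_\bullet(f)\kappa_Q$. The augmentation $p:C_\bullet(Q)\to Q$ is a homotopy equivalence, and $p\phi=f\,\mathsf F(p)$. If $j$ is a homotopy inverse of $p$, then
$$[\phi]=[jp\phi]=[jf\,\mathsf F(p)]=[f\,\mathsf F(pj)]=[f].$$

By Yoneda's lemma, the diagonal component of $\kappa$ at a summand $P\otimes\operatorname{Hom}(P',-)$ has the form
$$v\otimes h\mapsto\sum_kf_k(v)\otimes\mathsf F(h)g_k,\qquad f_k:\mathsf FP\to P,\quad g_k:P'\to\mathsf FP'.$$
Summing over all summands gives $[f]=[\phi]=\sum_k\pm(f,g_k)[f_k]$, where the $f_k$, the $g_k$ and the signs do not depend on $f$. The lemma follows by linearity. ∎

Taking $\mathsf F=\operatorname{id}$ recovers Lenzing's theorem: nilpotent endomorphisms have class zero in $\operatorname{Tr}\mathcal P$. Hence $\operatorname{Tr}\mathcal P$ has a basis given by the identities of the indecomposable projectives.

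### 5.3. Admissibility

**Proposition 5.2.** The module $H$ is admissible.

*Proof.* The category $\mathcal O^I$ has finite global dimension. So $\operatorname{Tr}(\mathcal N/t)$ lies in degree zero and has basis $\{b_w:w\in W^I\}$. By (K1) and Lemma 2.1(b), $H$ is non-negatively graded and $H_0\cong\Gamma$.

For $B\in\mathcal I$, the functor $B\otimes-$ sends all of $\mathcal N/t$ into $\mathcal I$. So the action of $[1_B]$ on $H$ factors through $\operatorname{Tr}(\mathcal N/t)$, and therefore kills $H_{>0}$. By Lemma 2.1(a), $eH_{>0}=0$.

It remains to prove $H=R\cdot eH$. For $\Theta\in\mathcal I$ put $M_\Theta=\operatorname{Tr}(\mathcal S,-\otimes\Theta)$. This is a morphism space in the horizontal trace of $\mathcal S$, in the sense of [GHW]. It is a graded $\mathcal A$-module, bounded below, via $[\psi]\cdot[f]=[\psi\otimes f]$.

**Claim.** $M_\Theta=R\cdot eM_\Theta$.

By Nakayama's lemma it suffices to show that $1-e$ kills
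$$M_\Theta/R_{>0}M_\Theta=\operatorname{Tr}(\mathcal P,-\otimes\Theta),$$
where $\mathcal P$ has morphism spaces $\mathbb C\otimes_R\operatorname{Hom}_{\mathcal S}$. By the mirror image of (K3), $\mathcal P$ is the category of projectives in a regular block of $\mathcal O$. So Lemma 5.1 applies. We must show that $((1-e)[f],g)=0$ for all $f:B\Theta\to B$ and $g:P\to P\Theta$ in $\mathcal S$.

Let $V=\operatorname{Hom}_{-R}(P,B)\cong BP^\vee$ be the Soergel bimodule of right $R$-linear maps. Let $\varphi$ be its endomorphism
$$\varphi(h)=f\,(h\otimes1_\Theta)\,g .$$
It factors through $\operatorname{Hom}_{-R}(P,B\Theta)\cong B\Theta P^\vee$, which lies in $\mathcal I$. Hence, by (K1) and Lemma 2.1(a), the degree zero component $[\varphi]_0$ of $[\varphi]\in\mathcal A$ lies in $e\,\mathbb CW$.

Define $\tau:\operatorname{Tr}\mathcal S\to\mathbb C$ by sending an endomorphism of $D$ to its trace on $\mathbb C\otimes_R\operatorname{Hom}_{\mathcal S}(R,D)$. This functional vanishes in non-zero degrees.

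For $D\in\mathcal S$ there is a natural isomorphism $\operatorname{Hom}_{\mathcal S}(P,DB)\cong\operatorname{Hom}_{\mathcal S}(R,DV)$ of left $R$-modules. It carries the operator defining $(1_D\otimes f,g)$ to composition with $1_D\otimes\varphi$. Thus
$$(c\,[f],g)=\tau(c\,[\varphi]_0)$$
for $c=[1_D]$, and hence for all $c\in\mathbb CW$. Taking $c=1-e$ proves the claim.

Now let $P\in\mathcal I$ and $\phi\in\operatorname{End}_{\mathcal N/t}(P)$. By rigidity there are $P'\in\mathcal S$, $\epsilon:PP'\to R$ and $\eta:R\to P'P$ with $(\epsilon\otimes1_P)(1_P\otimes\eta)=1_P$. Put $\Theta=PP'\in\mathcal I$ and $g=(1_P\otimes\eta)\phi:P\to\Theta P$. The rule
$$[f:B\Theta\to B]\longmapsto[(f\otimes1_P)(1_B\otimes g)]$$
defines an $\mathcal A$-linear map $M_\Theta\to H$, which sends $[\epsilon]$ to $[\phi]$. By the claim, $[\phi]\in R\cdot eH$. ∎

For a filtered vector space $V$, write $\operatorname{Rees}V=\bigoplus_iV_{\le i}\,t^i$.

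**Proposition 5.3.** We have $H\cong K$ and $\tilde H_J\cong\operatorname{Rees}(Y_J,G)$. In particular $\tilde H_J$ is free over $\mathbb C[t]$ of rank $|X_J|$.

*Proof.* By Proposition 5.2 and Theorem 3.1, $H$ is a quotient of $K$. So $\dim H\le|X|$ by Proposition 4.1.

By flatness, $E_\emptyset/(t-1)$ is a non-zero finite-dimensional algebra. Its trace $H'=\tilde H/(t-1)$ is non-zero, since $1$ has non-zero trace in the regular representation. The left and right actions of $R^W$ on a Soergel bimodule agree, so $R^W$ acts on $H'$ by evaluation at $u$. Lemma 2.1(c) gives $\dim H'\ge|X|$.

A finitely generated graded $\mathbb C[t]$-module whose rank is at least the dimension of its fibre at $0$ is free. So $\tilde H$ is free of rank $|X|$, and $H\cong K$.

It follows that $H'$ is induced from a one-dimensional $R\rtimes W_I$-module supported at $u$. As $W$-modules, $H'\cong H\cong Y$, so $H'$ contains the trivial representation. By Frobenius reciprocity the inducing character of $W_I$ is trivial. Hence $H'\cong Y$ as $\mathcal A$-modules.

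Under this isomorphism $\tilde H_0$ maps onto $\Gamma$. By Nakayama's lemma $\tilde H=R[t]\tilde H_0$, so $\tilde H_i$ maps onto $G_i$. Thus $\tilde H=\operatorname{Rees}(Y,G)$. For general $J$ apply (6). ∎

## 6. Proof of Theorem A

**Part 1.** Put $Z=Z(\mathcal O^I_J)=Z(E_J/t)$ and $\tilde Z=Z(E_J)$. By (K4), the symmetrising form gives a $Z$-linear duality
$$Z_i\cong\big((\tilde H_J/t)_{a-\ell(w_J)-i}\big)^*.\tag7$$
Hence $\dim Z=|X_J|$, and $Z$ acts faithfully on $\tilde H_J/t$.

Since $E_J$ is torsion-free, so is $E_J/\tilde Z$. Therefore $\tilde Z/t\to Z$ is injective. It follows that the action map
$$\rho:\tilde Z\to\operatorname{End}_{\mathbb C[t]}(\tilde H_J)=\operatorname{Rees}(\operatorname{End}Y_J)$$
is injective modulo $t$. Being a map of graded free modules, it is split injective. So $\tilde Z$ is the Rees algebra of a subalgebra $Z'\subseteq\operatorname{End}Y_J$ with the induced filtration, and
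$$\dim Z'=\dim\tilde Z/t\le|X_J|.$$

Left multiplication maps $R^J$ into $\tilde Z$. Since $R^J$ separates $W_J$-orbits, $Z'$ contains $\operatorname{Fun}(X_J)$. Thus $Z'=\operatorname{Fun}(X_J)$ and $\tilde Z/t=Z$. The induced filtration on $Z'$ is $F$ by definition. This proves part 1.

**Part 2.** Part 1 gives the statement for the whole of $\mathcal O^I_J$. This category may have several blocks, so we prove the inequality "$\le$" for each of them.

Let $A=\operatorname{End}_{\mathcal N_J}(\bigoplus_{w\in W}B_w)$. The block idempotents of $A/t$ lift to orthogonal idempotents of degree zero in $A$. The lifts are central, because the off-diagonal components vanish by Nakayama's lemma.

The map $\operatorname{Tr}(E_J/(t-1))\to\operatorname{Tr}(A/(t-1))$ is injective. For $J=\emptyset$ it is an $\mathcal A$-linear map out of the simple module $Y$, and it is non-zero because a non-zero idempotent has non-zero class. The general case follows from (5). For the summands belonging to a block $\beta$ we obtain
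$$\dim Z_\beta=\operatorname{rk}\tilde H_{J,\beta}\le\operatorname{rk}\operatorname{Tr}A_\beta\le\dim\operatorname{Tr}(A_\beta/t).$$
By §5.2, the last number is the number of simple modules in $\beta$. Summing over $\beta$ gives an equality, so equality holds for each block.

For non-integral blocks use [So1, Theorem 11]. It identifies a block of $\mathcal O$ with an integral block for its integral Weyl group, preserving the labels of simple modules. If the parabolic subcategory is non-zero, the simple roots of the Levi subalgebra are integral, hence simple in the integral root system. Local finiteness of a simple module is then the same condition on its label on both sides. So the parabolic subcategory is equivalent to some $\mathcal O^I_J$.

**Part 3.** On complexes of projective-injectives, the derived shuffling functor $\mathsf C_s$ is tensor product with the complex $R\to B_s$. It therefore acts on $H$ by $b_s-1=-s$.

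The action on the centre in [St, §3] is characterised by $\mathsf C_s(z_P)=(s\cdot z)_{\mathsf C_sP}$ in the homotopy category. Taking alternating sums of classes gives $s(zh)=(s\cdot z)\,s(h)$ for $h\in H$. Since $Z$ acts faithfully on $H=\operatorname{gr}_GY$, this is the action induced on $\operatorname{gr}_FY$ by permuting $X$. As a $W$-module, $\operatorname{gr}_FY\cong Y=\operatorname{Ind}_{W_I}^W\mathbb C$.

**Part 4.** The formula for $\dim Z_i(\mathcal O^I_J)$ follows from (6), (7) and Proposition 4.1.

Now let $J=\emptyset$. Since $\mathcal O^I$ is indecomposable, $Z_0=\mathbb C$. By (7), $H$ has top degree $a$ and $\dim H_a=1$. The trivial representation occurs exactly once in $H$. By (K2) and Lemma 2.1(b), it does not occur in $R_i\otimes\Gamma$ for $i<a$. So $H_a$ is the trivial representation.

Equip $Y$ with the bilinear form $\sum_{x\in X}f(x)g(x)$. We have just shown that $G_{a-1}=1^\perp$. If $z\in F_i$, then $zG_{a-1-i}\subseteq G_{a-1}$, so $F_i\subseteq G_{a-1-i}^\perp$. By (7) the dimensions agree. Thus
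$$F_i=G_{a-1-i}^{\perp}.\tag8$$
Consequently $Z_i\cong H_{a-i}^*$ as $W$-modules. Representations of $W$ are self-dual, so Proposition 4.1 completes the proof. ∎

## 7. Springer fibres

Identify a Cartan subalgebra of $\mathfrak g'$ with $\mathfrak h^*$ as a reflection representation, and choose $u$ to be a cocharacter. We use three known facts.

**(S1)** The odd cohomology of $\mathcal B_\nu$ vanishes [DLP], and the fixed points of $u$ on $\mathcal B_\nu$ are indexed by $X$. Equivariant localisation (see [GM]) therefore gives a $W$-stable algebra filtration $F'$ of $Y$ such that $R_{\le i}\cdot1\subseteq F'_i$ and $\operatorname{gr}_{F'}Y=H^{2*}(\mathcal B_\nu)$. This identification respects the $R$-algebra structure and the Springer action.

**(S2)** An irreducible constituent $\chi$ of $H^{2i}(\mathcal B_\nu)$ has $a$-invariant at most $i$. Indeed, if $\chi$ is attached to the orbit of $\nu'$ by the Springer correspondence, then $i\ge\dim\mathcal B_{\nu'}$ by [BM], and $\dim\mathcal B_{\nu'}$ is at least the $a$-invariant of $\chi$ [L3, §10; GeM, §2].

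**(S3)** The homology of $\mathcal B_\nu$ is generated over $R$ by its top degree [Ka]. Dually, every non-zero graded $R$-submodule of $H^*(\mathcal B_\nu)$ meets the top degree.

*Proof of Theorem B.* All constituents of $\Gamma$ have $a$-invariant $a$. By (S2), $F'_{a-1}\perp\Gamma$. Since $F'_i\cdot R_{\le a-1-i}\subseteq F'_{a-1}$, equation (8) gives
$$F'_i\subseteq G_{a-1-i}^\perp=F_i .$$
Let $\Phi:\operatorname{gr}_{F'}Y\to\operatorname{gr}_FY$ be the map induced by the identity.

Clearly 1 implies 2. The top degree of $Z(\mathcal O^I)$ is $a$, and its dimension is $\dim\Gamma=|\mathcal L|$. Since $\mathcal B_\nu$ is equidimensional, 2 implies 3.

Assume 3. Then $F'_a=Y$, and the subspaces $F'_{a-1}\subseteq F_{a-1}$ both have codimension $|\mathcal L|$. So $\Phi$ is bijective in the top degree. By (S3) it is injective. Both sides have dimension $|X|$, so it is an isomorphism. ∎

### Examples

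**Type $A$.** Let $W_I$ be the Young subgroup of a partition $\mu$. By Young's rule and the content formula for $\Omega$, $\Gamma$ is the Specht module $S^\mu$. Its $a$-invariant is $\sum_i(i-1)\mu_i=\dim\mathcal B_\nu$, and its dimension is the number of components of $\mathcal B_\nu$. So $\Phi$ is an isomorphism. This proves the Brundan–Stroppel theorem without cyclotomic Hecke algebras.

**Type $G_2$, $|I|=1$.** Here $X$ is a regular hexagon and $\Gamma$ is the space of functions with sum zero. The centre has Hilbert series $1+5q$. The two relevant Springer fibres have dimensions $2$ and $3$, so $\Phi$ is not an isomorphism.

**Type $D_4$, $I$ the three outer nodes.** We may take $X$ to be the set of $24$ roots. Polynomial degree splits $Y$ orthogonally into irreducible $W(F_4)$-modules of dimensions $1,4,9,8,2$. On these $\Omega$ acts by $12,6,4,0,0$, so $\Gamma$ is the sum of the last two. Multiplication by a linear form maps each piece into the sum of its neighbours. Hence the centre has Hilbert series
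$$1+4q+9q^2+10q^3 .$$
The element $\nu$ has Jordan type $(3,2,2,1)$, and $\dim\mathcal B_\nu=4$. So the Springer fibre description fails in this simply laced case, although the total dimensions agree.

## References

[BGS] A. Beilinson, V. Ginzburg, W. Soergel, *Koszul duality patterns in representation theory*, J. Amer. Math. Soc. 9 (1996).

[BM] W. Borho, R. MacPherson, *Partial resolutions of nilpotent varieties*, Astérisque 101–102 (1983).

[B1] J. Brundan, *Centers of degenerate cyclotomic Hecke algebras and parabolic category O*, Represent. Theory 12 (2008).

[B2] J. Brundan, *Symmetric functions, parabolic category O and the Springer fiber*, Duke Math. J. 143 (2008).

[BO] J. Brundan, V. Ostrik, *Cohomology of Spaltenstein varieties*, Transform. Groups 16 (2011).

[CM] K. Coulembier, V. Mazorchuk, *Some homological properties of category O. IV*, arXiv:1509.04391.

[DLP] C. De Concini, G. Lusztig, C. Procesi, *Homology of the zero-set of a nilpotent vector field on a flag manifold*, J. Amer. Math. Soc. 1 (1988).

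[DJO] C. Dunkl, M. de Jeu, E. Opdam, *Singular polynomials for finite reflection groups*, Trans. Amer. Math. Soc. 346 (1994).

[ES] M. Ehrig, C. Stroppel, *2-row Springer fibres and Khovanov diagram algebras for type D*, Canad. J. Math. 68 (2016).

[EL] B. Elias, A. Lauda, *Trace decategorification of the Hecke category*, arXiv:1504.05267.

[EG] P. Etingof, V. Ginzburg, *Symplectic reflection algebras, Calogero–Moser space, and deformed Harish-Chandra homomorphism*, Invent. Math. 147 (2002).

[GP] A. Garsia, C. Procesi, *On certain graded $S_n$-modules and the q-Kostka polynomials*, Adv. Math. 94 (1992).

[GI] M. Geck, L. Iancu, *Ordering Lusztig's families in type $B_n$*, arXiv:1205.3762.

[GeM] M. Geck, G. Malle, *On special pieces in the unipotent variety*, Experiment. Math. 8 (1999).

[GM] M. Goresky, R. MacPherson, *On the spectrum of the equivariant cohomology ring*, Canad. J. Math. 62 (2010).

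[GHW] E. Gorsky, M. Hogancamp, P. Wedrich, *Derived traces of Soergel categories*, arXiv:2002.06110.

[HL] J. Hu, N. Lam, *Symmetric structure for the endomorphism algebra of projective-injective module in parabolic category*, arXiv:1702.05834.

[Ir] R. Irving, *Projective modules in the category $\mathcal O_S$: self-duality*, Trans. Amer. Math. Soc. 291 (1985).

[Ka] S. Kato, *A homological study of Green polynomials*, arXiv:1111.4640.

[LW] N. Libedinsky, G. Williamson, *The anti-spherical category*, arXiv:1702.00459.

[L1] G. Lusztig, *Characters of reductive groups over a finite field*, Ann. of Math. Stud. 107 (1984).

[L2] G. Lusztig, *Hecke algebras with unequal parameters*, CRM Monogr. Ser. 18 (2003).

[L3] G. Lusztig, *A unipotent support for irreducible representations*, Adv. Math. 94 (1992).

[MS] V. Mazorchuk, C. Stroppel, *Projective-injective modules, Serre functors and symmetric algebras*, arXiv:math/0508119.

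[Po] A. Polishchuk, *Lefschetz type formulas for dg-categories*, Selecta Math. 20 (2014).

[So1] W. Soergel, *Kategorie O, perverse Garben und Moduln über den Koinvarianten zur Weylgruppe*, J. Amer. Math. Soc. 3 (1990).

[So2] W. Soergel, *The combinatorics of Harish-Chandra bimodules*, J. Reine Angew. Math. 429 (1992).

[St] C. Stroppel, *Parabolic category O, perverse sheaves on Grassmannians, Springer fibres and Khovanov homology*, arXiv:math/0608234.
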